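\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,enumitem}
\usepackage{hyperref}
\setlist[enumerate,1]{label=\textup{(\arabic*)}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand*{\C}{\mathbb C}
\newcommand*{\Z}{\mathbb Z}
\newcommand*{\R}{\mathbb R}
\newcommand*{\T}{\mathbb T}
\newcommand*{\Comp}{\mathbb K}
\newcommand*{\KK}{\mathrm{KK}}
\newcommand*{\K}{\mathrm{K}}
\newcommand*{\KKcat}{\mathfrak{KK}}
\newcommand*{\Tri}{\mathfrak T}
\newcommand*{\Boot}{\mathfrak B}
\newcommand*{\Vis}{\mathfrak V}
\newcommand*{\Hilb}{\mathcal H}
\newcommand*{\Cst}{\mathrm C^*}
\newcommand*{\Cont}{\mathrm C}
\newcommand*{\id}{\mathrm{id}}
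\newcommand*{\red}{\mathrm r}
\newcommand*{\loc}{\mathrm{loc}}
\newcommand*{\defeq}{\mathrel{\vcentcolon=}}
\newcommand*{\into}{\rightarrowtail}
\newcommand*{\prto}{\twoheadrightarrow}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Complete invariants in ordinary KK-theory]{Classification up to equivariant KK-equivalence by invariants in ordinary KK-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that equivariant Kasparov theory is a natural direct summand of ordinary Kasparov theory. If \(G\) is any subgroup of a finitely presented group, then there is a surjection \(\Gamma\to G\) for which the descent map \(\KK^G(A,B)\to\KK(A\rtimes\Gamma,B\rtimes\Gamma)\) is split injective for all separable \(G\)-\(\Cst\)-algebras. A single equation describes its image. So one crossed product and one KK-class form a complete invariant. We get a similar invariant for nuclear \(\Cst\)-algebras over any finite space. Crossed products by \(G\) and its subgroups do not suffice: if \(G\) has torsion, then they may all be KK-contractible for an action that is not equivariantly contractible. For finite groups, we compute the obstruction classes behind this and use them to characterise the equivariant bootstrap class.
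\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Equivariant Kasparov theory classifies outer actions of amenable groups on Kirchberg algebras, and it classifies nuclear, strongly purely infinite \(\Cst\)-algebras with a given primitive ideal space (see \cite{Gabe-Szabo,Gabe}). This leaves the problem of deciding when two objects of an equivariant Kasparov category are isomorphic. Meyer~\cite{Meyer:Obstruction} reduces this to ordinary KK-theory in two cases. An action of~\(\Z\) on~\(A\) is determined up to \(\KK^\Z\)-equivalence by~\(A\) and the class of the generating automorphism in \(\KK_0(A,A)\). And a nuclear \(\Cst\)-algebra over a unique path space is determined by the KK-classes of certain inclusions of ideals. Both proofs need projective resolutions of length~\(1\). The obstruction classes of~\cite{Bentmann-Meyer} reach length~\(2\).

Here we construct complete KK-valued invariants with no restriction on the homological dimension. They exist for all subgroups of finitely presented groups and for all finite \(T_0\)-spaces. The groups need not be amenable or satisfy the Baum--Connes conjecture, and the \(\Cst\)-algebras need not satisfy a Universal Coefficient Theorem. The invariants determine the equivariant Kasparov groups as well as the isomorphism classes of objects.

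We explain this for a subgroup~\(G\) of a finitely presented group. By Higman's Embedding Theorem, this allows any recursively presented group. A variant of the Rips construction gives an extension \(N\into\Gamma\prto G\), where \(\Gamma\) is contained in a torsion-free hyperbolic group and \(N\) is infinite and has property~(T). Let \(C\) be the full group \(\Cst\)-algebra of the fibre product \(\Gamma\times_G\Gamma\). A \(G\)-\(\Cst\)-algebra~\(A\) is also a \(\Gamma\)-\(\Cst\)-algebra. We cut down the dual coaction on \(A\rtimes\Gamma\) by a Kazhdan projection and get an explicit \(^*\)-homomorphism
\[
\delta_A\colon A\rtimes\Gamma\to C\otimes_{\max}(A\rtimes\Gamma).
\]
Our main result, Theorem~\ref{the:groups}, says that descent is an isomorphism
\[
\KK^G_0(A,B)\cong
\bigl\{f\in\KK_0(A\rtimes\Gamma,B\rtimes\Gamma) :
(\id_C\otimes f)\circ[\delta_A]=[\delta_B]\circ f\bigr\},
\]
and that the right hand side is a natural direct summand of \(\KK_0(A\rtimes\Gamma,B\rtimes\Gamma)\). So the pair \((A\rtimes\Gamma,[\delta_A])\) is a complete invariant. We also describe its range. Theorem~\ref{the:spaces} is the analogous classification for \(\Cst\)-algebras over a finite space. In contrast to the description of ideal-related E-theory by cosheaves in~\cite{Bunke}, these invariants involve no higher coherence data.

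One may hope to use crossed products by~\(G\) and its subgroups instead of~\(\Gamma\). The Universal Coefficient Theorems for finite groups in \cite{Koehler,Meyer-Nadareishvili,Meyer-Nadareishvili:Squarefree} are built from these, but they only apply in the equivariant bootstrap class. As far as we know, it was open even for \(G=\Z/2\) whether \(A\) is \(\KK^G\)-contractible once \(A\) and \(A\rtimes G\) are KK-contractible. We show that this is false. Any countable group with torsion and any disconnected compact Lie group acts on an exact \(\Cst\)-algebra that is not equivariantly contractible, although all its twisted crossed products by closed subgroups are KK-contractible. So crossed products by subgroups do not detect the equivariant bootstrap class of a non-trivial finite group. It also follows that the strong Baum--Connes property for discrete quantum groups, formulated through torsion actions (see \cite{Meyer:Homology_II,Arano-Skalski,DeCommer-Martos-Nest}), fails for the dual of any disconnected compact Lie group.

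For finite groups, we compute exactly what the crossed products miss. Let \(G=\Z/2\), with generator~\(h\) and non-trivial character~\(\chi\). Both act on any object of~\(\KKcat^G\). The obstruction is the localisation of~\(A\) at \((1-h)(1-\chi)\). A general finite group has one such obstruction for each cyclic subgroup. An action belongs to the equivariant bootstrap class if and only if these obstructions vanish and the crossed products by cyclic subgroups belong to the ordinary bootstrap class.

All our constructions rest on one Fredholm bimodule over a hyperbolic group. The idea to pair a Kazhdan projection in a maximal tensor product with the two-sided regular representation is due to Skandalis~\cite{Skandalis}. He used it to show that certain group \(\Cst\)-algebras are not K-nuclear. The two-sided action on the Gromov compactification also underlies Ozawa's bi-exactness \cite[Chapter~15]{Brown-Ozawa} and Emerson's Poincar\'e duality~\cite{Emerson}. Our use of property~(T) has a cost. The algebras \(A\rtimes\Gamma\) are usually not nuclear, so the invariants are not meant to be computed by K-theory. And we do not know whether there are nuclear counterexamples of the kind described above.

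Section~\ref{sec:invariants} builds the bimodule and the complete invariants for groups and for spaces. Section~\ref{sec:obstruction} computes the obstruction classes for finite groups. In Section~\ref{sec:comparison}, we show that they can be non-zero, and we decide for which groups the crossed products by subgroups detect equivariant KK-equivalences.

\section{Complete invariants with values in KK}
\label{sec:invariants}

We write \(\KKcat\), \(\KKcat^G\) and \(\KKcat^X\) for the Kasparov categories of separable \(\Cst\)-algebras, of those with an action of a group~\(G\), and of those over a space~\(X\). They are triangulated and have countable direct sums, so idempotents split in them. Tensor products of \(\Cst\)-algebras are \emph{maximal}, and crossed products are full unless marked as reduced.

We shall use the universal property of these categories (see \cite{Meyer:Generalized,Meyer-Nest:BC,Meyer-Nest:Bootstrap}). It shows that crossed products, maximal tensor products and passage to the ideal over an open subset define functors between them. Moreover, any arrow is a composite of classes of equivariant \(^*\)-homomorphisms and inverses of such classes. So a transformation between two functors on a Kasparov category is natural once it is natural for equivariant \(^*\)-homomorphisms.

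The formal part of our argument is a variant of a standard argument for separable functors (compare~\cite{Balmer}). Let \(\Tri\) be an additive category and let \(F\colon\Tri\to\KKcat\) and \(L\colon\KKcat\to\Tri\) be additive functors. They need not be adjoint. Let \(T\defeq F\circ L\). Let \(\KKcat[T]\) be the category of pairs \((B,\delta)\) with \(\delta\in\KK_0(B,TB)\). An arrow \((B,\delta)\to(B',\delta')\) is an element \(f\in\KK_0(B,B')\) with \(T(f)\delta=\delta'f\).

\begin{lemma}
\label{lem:formal}
Let \(\Tri_0\subseteq\Tri\) be a full subcategory. Assume that there are natural arrows \(\eta_A\colon A\to LFA\) and \(\varepsilon_A\colon LFA\to A\) for \(A\) in~\(\Tri_0\) with \(\varepsilon_A\eta_A=\id_A\).
\begin{enumerate}
\item The map \(F\colon\Tri_0(A,A')\to\KK_0(FA,FA')\) has a natural left inverse.
\item The functor \(\Tri_0\to\KKcat[T]\), \(A\mapsto(FA,F(\eta_A))\), is fully faithful.
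\item\label{en:range} Let \(\Tri_0=\Tri\) and let idempotents split in~\(\Tri\). A pair \((B,\delta)\) is isomorphic to one in the range of this functor if and only if \(T(\delta)\delta=F(\eta_{LB})\delta\) and there is \(\mu\in\KK_0(TB,B)\) with \(\mu\delta=\id_B\) and \(\delta\mu=F(\varepsilon_{LB})T(\delta)\).
\end{enumerate}
\end{lemma}

\begin{proof}
Let \(r(f)\defeq\varepsilon_{A'}L(f)\eta_A\). This is natural, and \(r(F(y))=\varepsilon_{A'}\eta_{A'}y=y\) for all \(y\colon A\to A'\). If \(T(f)F(\eta_A)=F(\eta_{A'})f\), then
\[
F(r(f))=F(\varepsilon_{A'})T(f)F(\eta_A)=F(\varepsilon_{A'}\eta_{A'})f=f.
\]
This proves the first two statements.

The conditions in~\ref{en:range} hold for \((FA,F(\eta_A))\) with \(\mu=F(\varepsilon_A)\) because \(\eta\) and~\(\varepsilon\) are natural with respect to the arrow~\(\eta_A\). Conversely, assume them and let \(e\defeq\varepsilon_{LB}L(\delta)\colon LB\to LB\). Then \(F(e)=\delta\mu\) is idempotent. So is~\(e\) because \(F\) is faithful. Let \(i\colon A\to LB\) be its image. There is an isomorphism \(f\colon FA\to B\) with \(\delta f=F(i)\). We compute
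\[
T(\delta)T(f)F(\eta_A)=T(F(i))F(\eta_A)=F(\eta_{LB})F(i)=F(\eta_{LB})\delta f=T(\delta)\delta f.
\]
Since \(T(\delta)\) has a left inverse, \(f\) is an isomorphism in \(\KKcat[T]\).
\end{proof}

\subsection{A Fredholm bimodule over a hyperbolic group}
\label{sec:bimodule}

Let \(\Gamma\) be an infinite hyperbolic group with word length~\(|\cdot|\) and Gromov compactification~\(\overline\Gamma\). We need three known facts.
\begin{enumerate}[label=\textup{(H\arabic*)}]
\item\label{en:H1} If \(f\in\Cont(\overline\Gamma)\), then \(f(x)-f(y)\to0\) when the Gromov product of \(x,y\in\Gamma\) tends to infinity. In particular, right translations extend to~\(\overline\Gamma\) and fix the boundary pointwise.
\item\label{en:H2} The left action on~\(\overline\Gamma\) is amenable. That is, there are finite sets \(S_n\subseteq\Gamma\) and continuous maps \(z\mapsto m^n_z\) from~\(\overline\Gamma\) to the probability measures on~\(S_n\) with \(\sup_z\|m^n_{tz}-t\,m^n_z\|_1\to0\) for all \(t\in\Gamma\).
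\item\label{en:H3} The group~\(\Gamma\) has a \(\gamma\)-element \(\gamma\in\KK^\Gamma_0(\C,\C)\). It factors through a proper \(\Gamma\)-\(\Cst\)-algebra, and it acts as the identity on \(\Cont(\overline\Gamma)\).
\end{enumerate}
For the first two, see \cite[Sections 4.3 and~5.3]{Brown-Ozawa}. The \(\gamma\)-element is built in~\cite{Kasparov-Skandalis}. It acts as the identity on \(\Cont(\overline\Gamma)\) by Tu's theorem~\cite{Tu} for the amenable groupoid \(\Gamma\ltimes\overline\Gamma\) (see also \cite[Section~8]{Meyer-Nest:BC}).

Let \(\Gamma\) act on \(\ell^2\Gamma\) by the left regular representation~\(\lambda\), and let \(\Cont(\overline\Gamma)\) act by multiplication. The first assertion of the following lemma is the bi-exactness of~\(\Gamma\).

\begin{lemma}
\label{lem:vectors}
There are unit vectors \(\xi_x\in\ell^2\Gamma\) for \(x\in\Gamma\) such that
\[
\lim_{x\to\infty}\|\xi_{t_1xt_2}-\lambda_{t_1}\xi_x\|=0,\qquad
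\lim_{x\to\infty}\|f\xi_x-f(x)\xi_x\|=0
\]
for all \(t_1,t_2\in\Gamma\) and \(f\in\Cont(\overline\Gamma)\).
\end{lemma}

\begin{proof}
For fixed \(n\) and~\(t\), \ref{en:H1} implies \(\|m^n_{xt}-m^n_x\|_1\to0\) for \(x\to\infty\). Choose an unbounded sequence of positive integers \(k(r)\) with \(k(r)\le k(r+1)\le k(r)+1\). Let it grow so slowly that the following holds for all large~\(r\) and all \(n\le k(r)\): the set~\(S_n\) lies in the ball of radius \(r/2\), and \(\|m^n_{xt}-m^n_x\|_1\le1/k(r)\) if \(|x|\ge r\) and \(|t|\le1\). Let \(m_x\) be the average of \(m^n_x\) over \(1\le n\le k(|x|)\). Then
\[
\lim_{x\to\infty}\|m_{t_1xt_2}-t_1m_x\|_1=0
\]
if \(|t_1|+|t_2|\le1\), and hence for all \(t_1,t_2\). The measures \(m'_x\defeq x\cdot m_{x^{-1}}\) have the same property because \(m_{t_2^{-1}x^{-1}t_1^{-1}}\) is close to \(t_2^{-1}m_{x^{-1}}\). For large~\(x\), any~\(y\) in the support of~\(m'_x\) has distance at most \(|x|/2\) from~\(x\). So the Gromov product of \(x\) and~\(y\) is at least \(|x|/2\). Thus \(\xi_x\defeq(m'_x)^{1/2}\) has both properties.
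\end{proof}

Let \(\Gamma^2=\Gamma\times\Gamma\) act on the set~\(\Gamma\) by \((t_1,t_2)\cdot x\defeq t_1xt_2^{-1}\). The diagonal subgroup fixes \(1\in\Gamma\). So evaluation at~\(1\) gives a map
\[
\KK^{\Gamma^2}_0(\C,\Cont_0(\Gamma))\to\KK^\Gamma_0(\C,\C).
\]

\begin{lemma}
\label{lem:lift}
The element \(1-\gamma\) belongs to the image of this map.
\end{lemma}

\begin{proof}
Let \(\mathcal T\) be the algebra of pairs \((f',f)\in\Cont(\overline\Gamma)\oplus\Cont(\overline\Gamma)\) with \(f'-f\in\Cont_0(\Gamma)\). Let \((t_1,t_2)\) act on~\(f'\) by two-sided translation and on~\(f\) by left translation with~\(t_1\). This preserves~\(\mathcal T\) by~\ref{en:H1}. The projection to~\(f\) gives a \(\Gamma^2\)-equivariant extension
\begin{equation}
\label{eq:extension}
\Cont_0(\Gamma)\into\mathcal T\prto\Cont(\overline\Gamma).
\end{equation}
We claim that it has an equivariant, completely positive, contractive section after tensoring with \(\Comp(\ell^2\Gamma^2)\) (compare~\cite{Thomsen} for this device). For \(t=(t_1,t_2)\), let \(\xi^t_x\defeq\lambda_{t_1}\xi_{t^{-1}\cdot x}\). Then \(\|\xi^t_x-\xi_x\|\to0\) for \(x\to\infty\). Let \(e_{t,t'}\) denote the matrix units and define
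\[
\sigma(f\otimes e_{t,t'})\defeq
\bigl(x\mapsto\langle\xi^t_x,f\xi^{t'}_x\rangle,\;f\bigr)\otimes e_{t,t'}.
\]
This belongs to \(\mathcal T\otimes\Comp(\ell^2\Gamma^2)\) by Lemma~\ref{lem:vectors}. At each \(x\in\Gamma\), the first component of~\(\sigma\) is the compression by the isometry \(e_t\mapsto\xi^t_x\otimes e_t\). So \(\sigma\) is a completely positive, contractive section. It is equivariant because \(\xi^{tt'}_x=\lambda_{t_1}\xi^{t'}_{t^{-1}\cdot x}\). This proves the claim.

Hence \(\KK^{\Gamma^2}_0(\C,-)\) maps~\eqref{eq:extension} to a sequence that is exact in the middle. Pull \(1-\gamma\) back along the first projection \(\Gamma^2\to\Gamma\) and compose with the unit map \(\C\to\mathcal T\). The result is mapped to~\(0\) in \(\KK^{\Gamma^2}_0(\C,\Cont(\overline\Gamma))\) by~\ref{en:H3}. So it lifts to \(\KK^{\Gamma^2}_0(\C,\Cont_0(\Gamma))\). Evaluation at~\(1\) extends to a unital homomorphism on~\(\mathcal T\). Therefore, it maps the lifting to \(1-\gamma\).
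\end{proof}

Now we add property~(T). A group~\(N\) with this property has a \emph{Kazhdan projection} \(P\in\Cst(N)\). In any representation, \(P\) is the projection onto the \(N\)-invariant vectors. The following theorem provides enough such groups.

\begin{theorem}[\cite{Ollivier-Wise}, see also \cite{Belegradek-Osin}]
\label{the:Rips}
Any finitely presented group is the quotient of a torsion-free hyperbolic group by a non-trivial normal subgroup with property~\textup{(T)}.
\end{theorem}

We call \(N\into\Gamma\prto G\) a \emph{Rips extension} if \(\Gamma\) is a subgroup of a torsion-free hyperbolic group and \(N\) is non-trivial and has property~(T). We always write \(q\) for the map \(\Gamma\to G\). By taking preimages in Theorem~\ref{the:Rips}, we get a Rips extension for any subgroup~\(G\) of a finitely presented group.

\begin{proposition}
\label{pro:bimodule}
Let \(N\into\Gamma\prto G\) be a Rips extension. There are a separable \(\Z/2\)-graded Hilbert space \(\Hilb=\bigoplus_{x\in\Gamma}\Hilb_x\), an even unitary representation~\(U\) of~\(\Gamma^2\) on~\(\Hilb\), and an odd self-adjoint operator \(\Theta=\bigoplus\Theta_x\) with the following properties:
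\begin{enumerate}
\item \(U_t\Hilb_x=\Hilb_{t\cdot x}\), and \(\Theta^2-1\) and \([\Theta,U_t]\) are compact for all \(t\in\Gamma^2\);
\item the space~\(\Hilb^N\) of vectors fixed by \(U_{(n,n)}\) for all \(n\in N\) is contained in~\(\Hilb_1\);
\item the compression~\(\Theta^N\) of~\(\Theta\) to~\(\Hilb^N\) and the representation \(U^N_{q(t)}\defeq U_{(t,t)}\) of~\(G\) on~\(\Hilb^N\) define the class \(1\in\KK^G_0(\C,\C)\).
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:lift} to the hyperbolic group that contains~\(\Gamma\). Restrict the resulting class to the group~\(\Gamma^2\) and to the direct summand \(\Cont_0(\Gamma)\), and represent it by a unital Kasparov cycle. Let \(\Hilb_x\) and~\(\Theta_x\) be its fibres. A compact operator on a Hilbert \(\Cont_0(\Gamma)\)-module is a family of compact operators whose norms vanish at infinity. So it is compact on~\(\Hilb\). This proves~(1).

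The group~\(N\) is infinite and has property~(T), so it is not virtually cyclic. The centraliser of any \(x\neq1\) in a torsion-free hyperbolic group is cyclic. So the \(N\)-conjugacy class of~\(x\) is infinite. If \(\xi\in\Hilb^N\), then the norms of the components of~\(\xi\) are constant on \(N\)-conjugacy classes. This implies~(2).

In any cycle for \(\KK^\Gamma_0(\C,\C)\), the Kazhdan projection of~\(N\) commutes with~\(\Gamma\), and it commutes with the Fredholm operator up to compact operators. The same holds for homotopies. So compression by~\(P\) defines a group homomorphism \(\KK^\Gamma_0(\C,\C)\to\KK^G_0(\C,\C)\). It maps \(1\) to~\(1\). Since \(\gamma\) factors through a proper algebra, it has a representative whose Hilbert space carries a non-degenerate covariant representation of \(\Cont_0(E)\) for a proper \(\Gamma\)-space~\(E\). An \(N\)-invariant unit vector would give an \(N\)-invariant probability measure on~\(E\). This is impossible because \(N\) is infinite. Thus \(\gamma\) is mapped to~\(0\). Now (3) follows from~(2) because \((\Hilb_1,\Theta_1)\) represents \(1-\gamma\).
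\end{proof}

\subsection{Actions of discrete groups}
\label{sec:groups}

Fix a Rips extension \(N\into\Gamma\prto G\). Let
\[
C\defeq\Cst(\Gamma\times_G\Gamma),\qquad
\Gamma\times_G\Gamma\defeq\{(t_1,t_2)\in\Gamma^2:q(t_1)=q(t_2)\}.
\]
Let \((A,\alpha)\) be a \(G\)-\(\Cst\)-algebra, and let \(\Gamma\) act on it through~\(q\). We write~\(u\) for the canonical unitaries in \(C\) and in the multiplier algebra of \(A\rtimes\Gamma\). Let \(P_A\) be the image of the Kazhdan projection under the representation \(n\mapsto u_{(1,n)}\otimes u_n\) of~\(N\). It commutes with \(1\otimes A\) and with \(u_{(t,t)}\otimes u_t\) for all \(t\in\Gamma\). So there is a \(^*\)-homomorphism
\begin{equation}
\label{eq:delta}
\delta_A\colon A\rtimes\Gamma\to C\otimes(A\rtimes\Gamma),\qquad
au_t\mapsto(u_{(t,t)}\otimes au_t)\,P_A.
\end{equation}

\begin{theorem}
\label{the:groups}
Let \(G\) be a subgroup of a finitely presented group and let \(N\into\Gamma\prto G\) be a Rips extension. Let \(A\) and~\(B\) be separable \(G\)-\(\Cst\)-algebras.
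\begin{enumerate}
\item The descent maps from \(\KK^G_0(A,B)\) to \(\KK_0(A\rtimes\Gamma,B\rtimes\Gamma)\) and to \(\KK_0(A\rtimes_\red\Gamma,B\rtimes_\red\Gamma)\) have natural left inverses.
\item An element \(f\in\KK_0(A\rtimes\Gamma,B\rtimes\Gamma)\) comes from \(\KK^G_0(A,B)\) if and only if
\begin{equation}
\label{eq:compatible}
(\id_C\otimes f)\circ[\delta_A]=[\delta_B]\circ f.
\end{equation}
\item Any KK-equivalence~\(f\) that satisfies~\eqref{eq:compatible} lifts to a unique \(\KK^G\)-equivalence. So \(A\cong B\) in~\(\KKcat^G\) if and only if such an~\(f\) exists.
\end{enumerate}
\end{theorem}

\begin{proof}
We are going to apply Lemma~\ref{lem:formal}. Let \(\Gamma\) act on \(\Cont_0(G)\) by right translation through~\(q\), and let \(D\defeq\Cont_0(G)\rtimes\Gamma\), with canonical unitaries~\(v_t\). Left translation makes~\(D\) a \(G\)-\(\Cst\)-algebra. Define
\[
F(A)\defeq A\rtimes\Gamma,\qquad L(B)\defeq D\otimes B.
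\]
Let \(1_g\in\Cont_0(G)\) be the characteristic function of \(g\in G\), and let \(\lambda\) and~\(\rho\) be the left and right regular representations on \(\ell^2G\). Since \(N\) is normal and acts trivially on \(\Cont_0(G)\), its Kazhdan projection is a central, \(G\)-invariant multiplier of~\(D\). The corresponding direct summand is
\[
PD\cong\Cont_0(G)\rtimes G\cong\Comp(\ell^2G).
\]
Here \(v_t\) becomes \(\rho_{q(t)}\), and \(G\) acts by conjugation with~\(\lambda\).

First we define~\(\eta_A\). There is a non-degenerate homomorphism~\(\Delta\) from~\(D\) to the multiplier algebra of \(LF(A)=D\otimes(A\rtimes\Gamma)\) with \(\Delta(1_g)=1_g\otimes1\) and \(\Delta(v_t)=v_t\otimes u_t\). For \(a\in A\), define the multiplier
\[
\tilde a\defeq\sum_{g\in G}1_g\otimes\alpha_g^{-1}(a).
\]
It commutes with \(1_g\otimes1\) and \(v_t\otimes u_t\). Both \(\Delta\) and \(a\mapsto\tilde a\) are \(G\)-equivariant, and \(\Delta(D)\tilde a\subseteq LF(A)\). So we get a natural \(G\)-equivariant \(^*\)-homomorphism
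\[
\eta'_A\colon\Comp(\ell^2G)\otimes A=PD\otimes A\to LF(A),\qquad
d\otimes a\mapsto\Delta(d)\tilde a.
\]
Let \(\eta_A\in\KK^G_0(A,LF(A))\) be its composite with the Morita equivalence between \(A\) and \(\Comp(\ell^2G)\otimes A\).

Next we define~\(\varepsilon_A\). Let \((\Hilb,U,\Theta)\) be as in Proposition~\ref{pro:bimodule}. Equip the Hilbert \(A\)-module \(\mathcal E_A\defeq\Hilb\otimes\ell^2G\otimes A\) with the \(G\)-action \(1\otimes\lambda\otimes\alpha\). Let \(\Cont_0(G)\) act by multiplication on \(\ell^2G\), and let
\[
v_t\mapsto U_{(t,1)}\otimes\rho_{q(t)}\otimes1,\qquad
u_t\mapsto U_{(1,t)}\otimes1\otimes1.
\]
Let \(a\in A\) act on the summand \(\Hilb_x\otimes e_g\otimes A\) by left multiplication with \(\alpha_{gq(x)}(a)\). The operator~\(v_t\) maps the summand at \((x,g)\) to the one at \((tx,gq(t)^{-1})\). This preserves \(gq(x)\), so \(v_t\) commutes with~\(A\). The operator~\(u_t\) maps the summand at \((x,g)\) to the one at \((xt^{-1},g)\). So it implements \(\alpha_{q(t)}\) on~\(A\). Thus we have commuting representations of \(D\) and \(A\rtimes\Gamma\). The first one is \(G\)-covariant and the second one commutes with the \(G\)-action. They combine to a \(G\)-covariant representation of \(LF(A)\).

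The operator \(\Theta\otimes1\otimes1\) is \(G\)-invariant and commutes with \(\Cont_0(G)\) and~\(A\). If \(k\in\Comp(\Hilb)\), then the product of \(k\otimes1\otimes1\) with the action of \(1_g\otimes a\) is compact on~\(\mathcal E_A\). So Proposition~\ref{pro:bimodule}.(1) shows that we have a Kasparov cycle. Let \(\varepsilon_A\in\KK^G_0(LF(A),A)\) be its class.

Let \(\varphi\colon A\to B\) be an equivariant \(^*\)-homomorphism. Then \(\varepsilon_B\circ LF(\varphi)\) is represented on~\(\mathcal E_B\). The class \(\varphi\circ\varepsilon_A\) is represented by the restriction of this cycle to the essential submodule \(\Hilb\otimes\ell^2G\otimes\overline{\varphi(A)B}\). These two cycles are homotopic. So \(\varepsilon\) is natural.

Now we compute \(\varepsilon_A\circ\eta'_A\). The projection \(\Delta(P)\) acts on~\(\mathcal E_A\) as the projection onto \(\Hilb^N\otimes\ell^2G\otimes A\). So we may compress the cycle to this submodule. Since \(\Hilb^N\subseteq\Hilb_1\), the multiplier~\(\tilde a\) acts there by left multiplication with~\(a\). And \(\Delta(v_t)\) acts by \(U^N_{q(t)}\otimes\rho_{q(t)}\otimes1\). We conjugate by the unitary
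\[
\xi\otimes e_g\otimes a\mapsto U^N_g\xi\otimes e_g\otimes a.
\]
Then the representation of \(\Comp(\ell^2G)\otimes A\) becomes the standard one on the last two tensor factors, and the \(G\)-action becomes \(U^N\otimes\lambda\otimes\alpha\). The Fredholm operator becomes \(\bigoplus_gU^N_g\Theta^N(U^N_g)^*\otimes1\), which is a locally compact perturbation of \(\Theta^N\otimes1\otimes1\). So the cycle is the exterior product of \((\Hilb^N,\Theta^N)\) with the Morita equivalence \(\ell^2G\otimes A\). By Proposition~\ref{pro:bimodule}.(3),
\[
\varepsilon_A\circ\eta_A=\id_A.
\]

Hence Lemma~\ref{lem:formal} applies. It gives~(1) for full crossed products. The unitaries~\(u_t\) permute the summands of~\(\mathcal E_A\) for \(x\in\Gamma\) freely, and \(A\) preserves these summands. So the representation of \(A\rtimes\Gamma\) on~\(\mathcal E_A\) is a regular one. Thus \(\varepsilon_A\) factors through the quotient \(D\otimes(A\rtimes_\red\Gamma)\) by a class that is again natural. Composing~\(\eta_A\) with this quotient map, we see that Lemma~\ref{lem:formal} also applies to reduced crossed products. This proves~(1).

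It remains to identify \(F(\eta_A)\) with \([\delta_A]\). We write \(w_t\) for the canonical unitaries in the crossed products of \(D\) and of \(\Comp(\ell^2G)\otimes A\) by~\(\Gamma\). We have \(FL(B)=(D\rtimes\Gamma)\otimes B\) and \(D\rtimes\Gamma=\Cont_0(G)\rtimes\Gamma^2\). The group~\(\Gamma^2\) acts transitively on~\(G\), and the stabiliser of~\(1\) is \(\Gamma\times_G\Gamma\). By Green's Imprimitivity Theorem, \(u_{(t_1,t_2)}\mapsto1_1w_{t_1}v_{t_2}\) identifies~\(C\) with a full corner in \(D\rtimes\Gamma\). So \(FL(B)\cong C\otimes B\) naturally in~\(\KKcat\). The functor~\(F\) maps the Morita equivalence in the definition of~\(\eta_A\) to the class of the corner embedding
\[
A\rtimes\Gamma\to(\Comp(\ell^2G)\otimes A)\rtimes\Gamma,\qquad
au_t\mapsto(1_1\rho_{q(t)}\otimes a)\,w_t.
\]
Its composite with \(\eta'_A\rtimes\Gamma\) maps \(au_t\) to \((1_1v_tw_t\otimes au_t)\Delta(P)\). This is~\eqref{eq:delta}. Now (2) and~(3) follow from Lemma~\ref{lem:formal}.(2).
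\end{proof}

The proof also determines which pairs \((B,\delta)\) with \(\delta\in\KK_0(B,C\otimes B)\) come from \(G\)-actions. They are those in Lemma~\ref{lem:formal}.\ref{en:range}. The arrows \(F(\eta_{LB})\) and \(F(\varepsilon_{LB})\) that occur there are the exterior products of \(\id_B\) with two fixed classes in \(\KK_0(C,C\otimes C)\) and \(\KK_0(C\otimes C,C)\). So we have described the category~\(\KKcat^G\) up to equivalence in terms of~\(\KKcat\).

\subsection{\texorpdfstring{$\Cst$}{C*}-Algebras over finite spaces}
\label{sec:spaces}

Let \(X\) be a finite \(T_0\)-space. Let \(U_x\) be the minimal open neighbourhood of \(x\in X\), and write \(x\preceq y\) if \(y\in U_x\). For a \(\Cst\)-algebra~\(B\), let \(i_x(B)\) be~\(B\) viewed as a \(\Cst\)-algebra over~\(X\) concentrated at~\(x\). Let \(\KKcat^X_\loc\) be the localising subcategory generated by all \(i_x(B)\). It contains all nuclear \(\Cst\)-algebras over~\(X\). An arrow in \(\KKcat^X_\loc\) is invertible once its restrictions to all~\(U_x\) are KK-equivalences (see~\cite{Meyer-Nest:Bootstrap}).

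\begin{theorem}
\label{the:spaces}
Let \(X\) be any finite \(T_0\)-space. There are a separable \(\Cst\)-algebra~\(C_X\), a functor \(F_X\colon\KKcat^X_\loc\to\KKcat\), and natural classes \(\delta_A\in\KK_0(F_XA,C_X\otimes F_XA)\) such that \(F_X\) induces isomorphisms
\[
\KK^X_0(A,B)\cong\{f\in\KK_0(F_XA,F_XB):(\id_{C_X}\otimes f)\circ\delta_A=\delta_B\circ f\}.
\]
The right hand side is a natural direct summand of \(\KK_0(F_XA,F_XB)\). In particular, \((F_XA,\delta_A)\) is a complete invariant for~\(A\).
\end{theorem}

Let \(d\) be the number of points in~\(X\). We first treat \(\Cst\)-algebras over the \(d\)-dimensional torus~\(Y\), viewed as a space. We describe these as \(\Cst\)-algebras with a homomorphism~\(\tau\) from~\(\Z^d\) to the central unitary multipliers. We use a Kazhdan group with a large centre to tell the points of~\(Y\) apart. A similar idea is used for von Neumann algebras in~\cite{Nicoara-Popa-Sasyk}.

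\begin{lemma}
\label{lem:torus}
The assumptions of Lemma~\textup{\ref{lem:formal}} hold for \(\Tri_0=\Tri=\KKcat^Y\), with functors \(F\) and~\(L\) that commute with \(-\otimes B\) for all separable \(\Cst\)-algebras~\(B\).
\end{lemma}

\begin{proof}
The preimage of \(\mathrm{Sp}_4(\Z)\) in the universal covering of \(\mathrm{Sp}_4(\R)\) has property~(T) (see \cite[Section~1.7]{BHV}). Its \(d\)th power~\(\tilde Q\) is a central extension of the finitely presented group \(Q\defeq\mathrm{Sp}_4(\Z)^d\) by~\(\Z^d\). Take \(\Gamma\prto Q\) as in Theorem~\ref{the:Rips} and let \(\tilde\Gamma\defeq\Gamma\times_Q\tilde Q\). This is a central extension of~\(\Gamma\) by~\(\Z^d\). It has property~(T) because this property passes to extensions. Let \(P\) be its Kazhdan projection. The quotient~\(\Gamma\) has property~(T) as well. Let \((\Hilb,U,\Theta)\) be as in Proposition~\ref{pro:bimodule} for \(N=\Gamma\).

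Let \(F(A)\) be the quotient of \(\Cst(\tilde\Gamma)\otimes A\) by the relations \(u_z\otimes\tau(z)=1\) for \(z\in\Z^d\). This is a maximal tensor product over \(\Cont(Y)\), so it defines a functor \(\KKcat^Y\to\KKcat\). Let \(L(B)\defeq\Cst(\tilde\Gamma)\otimes B\) with \(\tau(z)\defeq u_z\otimes1\). Let \(\Delta(u_t)\defeq u_t\otimes u_t\), viewed as a multiplier of \(LF(A)\). Define
\[
\eta_A\colon A\to LF(A),\qquad a\mapsto\Delta(P)(1\otimes a).
\]
This \(^*\)-homomorphism is \(\Cont(Y)\)-linear because \((u_z\otimes u_z)\Delta(P)=\Delta(P)\).

Choose liftings \(\tilde x\in\tilde\Gamma\) for \(x\in\Gamma\) with \(\tilde1=1\). For \(t_1,t_2\in\tilde\Gamma\) and \(x\in\Gamma\), write \(t_1\tilde xt_2^{-1}=z\tilde y\) with \(z\in\Z^d\) and \(y\in\Gamma\). Let \((t_1,t_2)\) map \(\Hilb_x\otimes A\) to \(\Hilb_y\otimes A\) by \(U_{(t_1,t_2)}\otimes\tau(z)\). This is a representation of \(\tilde\Gamma^2\) on \(\Hilb\otimes A\) that commutes with left multiplication by~\(A\). The elements \((z,1)\) and \((1,z)\) act by \(\tau(z)\) and \(\tau(z)^{-1}\), respectively. So we get a \(\Cont(Y)\)-linear representation of \(LF(A)\). The factors \(\tau(z)\) are diagonal with respect to \(x\in\Gamma\) and commute with \(\Theta\otimes1\). Hence \(\Theta\otimes1\) gives a Kasparov cycle. Its class \(\varepsilon_A\in\KK^Y_0(LF(A),A)\) is natural for the same reason as above.

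The diagonal copy of~\(\tilde\Gamma\) permutes the summands \(\Hilb_x\otimes A\) for \(x\neq1\) with infinite orbits. So it has no invariant vectors there after tensoring with any representation of~\(A\). On \(\Hilb_1\otimes A\), it acts by \(U_{(t,t)}\otimes1\). Thus \(\Delta(P)\) acts as the projection onto \(\Hilb^\Gamma\otimes A\). Proposition~\ref{pro:bimodule}.(3) gives \(\varepsilon_A\circ\eta_A=\id_A\).
\end{proof}

Next we relate \(X\) to~\(Y\). For \(w\in\R^X\), let \(M(w)\subseteq X\) be the set of all~\(x\) for which the coordinate~\(w_x\) is maximal. For \(I\subseteq X\), let
\[
W_I\defeq\{w\in\R^X:M(w)\text{ is a totally ordered subset of }I\}.
\]
This is open because \(M(w')\subseteq M(w)\) for \(w'\) near~\(w\). We embed \(\R^X\) as an open subset of~\(Y\). The map \(W_X\to X\), \(w\mapsto\min M(w)\), is continuous because the preimage of an open subset~\(U\) is~\(W_U\). Restricting to~\(W_X\) and pushing forward along this map gives a functor \(\Psi\colon\KKcat^Y\to\KKcat^X\). In the other direction, let
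\[
\Phi(A)\defeq\{f\in\Cont_0(W_X,A):f(w)\in A(U_y)\text{ for all }w\in W_X,\ y\in M(w)\}.
\]
This is the ideal in \(\Cont_0(W_X)\otimes A\) over the open subset \(\bigcup_xW_{\overline{\{x\}}}\times U_x\) of \(W_X\times X\). So it defines a functor \(\Phi\colon\KKcat^X\to\KKcat^Y\). Both functors are triangulated and commute with countable direct sums and with \(-\otimes B\). If \(f\in\Phi(A)\) vanishes outside~\(W_U\), then it takes values in \(A(U)\). So the inclusion
\[
j_A\colon\Psi\Phi(A)\to\Cont_0(\R^X)\otimes A
\]
is a natural \(^*\)-homomorphism over~\(X\).

\begin{lemma}
\label{lem:retract}
The class of~\(j_A\) is invertible in~\(\KKcat^X\) for all \(A\) in \(\KKcat^X_\loc\).
\end{lemma}

\begin{proof}
The objects for which \(j_A\) is invertible form a localising subcategory that is closed under \(-\otimes B\). So we may assume \(A=i_x(\C)\). Then both sides are nuclear, and it suffices to consider the restriction to~\(U_z\) for \(z\in X\). Both sides vanish there unless \(z\preceq x\). In that case, the restriction is the inclusion \(\Cont_0(W_I)\to\Cont_0(\R^X)\) for \(I=\{y:z\preceq y\preceq x\}\).

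Let \(e_z\in\R^X\) be the basis vector at~\(z\). If \(r\ge0\), then \(M(w+re_z)\subseteq M(w)\cup\{z\}\). Since \(z\) is the least element of~\(I\), the set~\(W_I\) is invariant under adding~\(re_z\). Hence its complement~\(Z\) is invariant under subtracting~\(re_z\). If \(w\in Z\), then \(M(w)\neq\{z\}\), so that \(w_z\le\max_{y\neq z}w_y\). Therefore, the map
\[
Z\times[0,\infty)\to Z,\qquad(w,r)\mapsto w-re_z,
\]
is proper. So \(\Cont_0(Z)\) is contractible, and the inclusion is a KK-equivalence.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{the:spaces}}]
Let \(F\) and~\(L\) be as in Lemma~\ref{lem:torus}. Let \(F_X\defeq F\circ\Phi\) and \(L_X(B)\defeq\Cont_0(\R^X)\otimes\Psi L(B)\). If \(A\) is in \(\KKcat^X_\loc\), then Lemma~\ref{lem:retract} and Bott periodicity give a natural isomorphism \(A\cong\Cont_0(\R^X)\otimes\Psi\Phi(A)\). This is a natural retract of \(L_XF_X(A)\) by Lemma~\ref{lem:torus}. So Lemma~\ref{lem:formal} applies with \(\Tri=\KKcat^X\) and \(\Tri_0=\KKcat^X_\loc\). All functors involved commute with \(-\otimes B\). Hence \(F_XL_X(B)\cong C_X\otimes B\) for \(C_X\defeq F_XL_X(\C)\).
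\end{proof}

Pointwise outer actions of a countable amenable group~\(G\) on stable Kirchberg algebras are cocycle conjugate if and only if they are \(\KK^G\)-equivalent~\cite{Gabe-Szabo}. And separable, nuclear, stable, \(\mathcal O_\infty\)-absorbing \(\Cst\)-algebras with primitive ideal space~\(X\) are isomorphic over~\(X\) if and only if they are \(\KK^X\)-equivalent, by Kirchberg's Theorem (see~\cite{Gabe}). This gives the following:

\begin{corollary}
Let \(G\) be an amenable subgroup of a finitely presented group. The pair \((A\rtimes\Gamma,[\delta_A])\) classifies pointwise outer \(G\)-actions on stable Kirchberg algebras up to cocycle conjugacy. Let \(X\) be a finite \(T_0\)-space. The pair \((F_XA,\delta_A)\) classifies separable, nuclear, stable, \(\mathcal O_\infty\)-absorbing \(\Cst\)-algebras with primitive ideal space~\(X\) up to isomorphism over~\(X\).
\end{corollary}

\section{Obstruction classes for finite groups}
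\label{sec:obstruction}

Let \(G\) be a finite group. The most obvious KK-valued invariant on~\(\KKcat^G\) is the family of crossed products \(A\rtimes H\) for \(H\subseteq G\). In this section, we determine the part of~\(\KKcat^G\) that it controls.

The \emph{equivariant bootstrap class}~\(\Boot^G\) consists of the objects that are \(\KK^G\)-equivalent to an action on a Type~I \(\Cst\)-algebra (see~\cite{DEM}). Meyer and Nadareishvili~\cite{Meyer-Nadareishvili} prove, using~\cite{Arano-Kubota}, that it is the localising subcategory generated by \(\Cont(G/H)\) for the cyclic subgroups \(H\subseteq G\). Let \(\Vis^G\) be the localising subcategory generated by all \(E\otimes B\), where \(E\) is in~\(\Boot^G\) and \(B\) carries the trivial action. We call its objects \emph{visible}. Here it is enough to use \(E=\Cont(G/H)\) for cyclic~\(H\). Restriction and induction preserve visibility. For an action of any locally compact group~\(G\), we call~\(A\) \emph{invisible} if
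\[
(A\otimes E)\rtimes G\cong0\quad\text{in }\KKcat
\]
for all separable Type~I \(G\)-\(\Cst\)-algebras~\(E\). Then all crossed products of~\(A\) by closed subgroups are KK-contractible, even when they are twisted by a scalar \(2\)-cocycle.

\begin{lemma}
\label{lem:visible}
Let \(G\) be finite and let \(A\) be an object of~\(\KKcat^G\).
\begin{enumerate}
\item \(A\) belongs to the localising subcategory generated by \(\Ind_H^G\Res_G^HA\) for the cyclic subgroups \(H\subseteq G\).
\item \(A\) is invisible if and only if \(A\rtimes H\cong0\) for all cyclic \(H\subseteq G\), if and only if \(\KK^G_*(V,A)=0\) for all visible~\(V\).
\end{enumerate}
\end{lemma}

\begin{proof}
The first statement holds for \(A=\C\), which belongs to~\(\Boot^G\). Tensoring with~\(A\) gives it in general. The objects~\(E\) with \((A\otimes E)\rtimes G\cong0\) form a localising subcategory, and \((A\otimes\Cont(G/H))\rtimes G\) is Morita equivalent to \(A\rtimes H\). This proves the first equivalence in~(2). The second one follows because
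\[
\KK^G_*(\Cont(G/H)\otimes B,A)\cong\KK^H_*(B,A)\cong\KK_*(B,A\rtimes H)
\]
for trivial actions on~\(B\), by the Green--Julg Theorem.
\end{proof}

So an arrow between visible objects is invertible once it induces KK-equivalences on all crossed products by cyclic subgroups. We now define the classes that obstruct visibility.

Let \(H\) be cyclic of order~\(n\) with generator~\(h\). Let \(\chi\) be the character with \(\chi(h)=\exp(2\pi\mathrm i/n)\). The group ring \(\Lambda_H\defeq\Z[H\times\hat H]\) acts on each object \((A,\alpha)\) of~\(\KKcat^H\). Namely, \(h\) acts by the class of the equivariant automorphism~\(\alpha_h\), and characters act by exterior product. These endomorphisms commute with all arrows in~\(\KKcat^H\). For~\(h\), this is because the action of~\(h\) on an equivariant Kasparov cycle identifies its two composites with~\(h\), up to a locally compact perturbation. Let
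\begin{equation}
\label{eq:s}
s_H\defeq(1-h)\prod_{p\mid n}\bigl(1-\chi^{n/p}\bigr)\in\Lambda_H,
\end{equation}
where \(p\) runs through the prime divisors of~\(n\). Let \(A[s_H^{-1}]\) be the homotopy colimit of \(A\to A\to A\to\dotsb\) with all arrows equal to~\(s_H\). The \emph{obstruction class} of~\(A\) is the canonical arrow
\[
o_H(A)\in\KK^H_0\bigl(A,A[s_H^{-1}]\bigr).
\]

\begin{lemma}
\label{lem:telescope}
The element~\(s_H\) acts invertibly on \(A[s_H^{-1}]\). The following are equivalent:
\begin{enumerate}
\item \(o_H(A)=0\);
\item \(A[s_H^{-1}]\cong0\);
\item \(\KK^H_*(A,B)=0\) whenever \(s_H\) acts invertibly on~\(B\);
\item \(A\) belongs to the localising subcategory generated by the cone of \(s_H\colon A\to A\).
\end{enumerate}
\end{lemma}

\begin{proof}
The Milnor sequence describes \(\KK^H_*(A[s_H^{-1}],B)\) as an extension of \(\varprojlim\) and \(\varprojlim^1\) of the groups \(\KK^H_*(A,B)\) along~\(s_H\). The element~\(s_H\) acts invertibly on both. So it acts invertibly on \(A[s_H^{-1}]\) by the Yoneda Lemma. If \(s_H\) acts invertibly on~\(B\), then the same sequence shows that \(o_H(A)\) induces an isomorphism \(\KK^H_*(A[s_H^{-1}],B)\cong\KK^H_*(A,B)\). This applies, in particular, to \(B=A[s_H^{-1}]\). Hence (1)--(3) are equivalent. A long exact sequence shows that the cone of~\(s_H\) satisfies~(3). So (4) implies~(3).

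The powers~\(s_H^k\) define a morphism from the constant inductive system~\(A\) to the one that defines \(A[s_H^{-1}]\). The \(3\times3\)-Lemma gives an exact triangle \(A\to A[s_H^{-1}]\to A'\to\Sigma A\), where \(A'\) is the cone of an endomorphism of the direct sum of the cones of the~\(s_H^k\). By the octahedral axiom, these cones are iterated extensions of the cone of~\(s_H\). So (2) implies~(4).
\end{proof}

\begin{theorem}
\label{the:obstruction}
Let \(G\) be a finite group. An object~\(A\) of~\(\KKcat^G\) is visible if and only if \(o_H(\Res_G^HA)=0\) for all cyclic subgroups \(H\subseteq G\).
\end{theorem}

\begin{proof}
Let \(H\) be cyclic. We claim that \(s_H\) acts as zero on the generators \(\Cont(H/K)\otimes B\) of~\(\Vis^H\). If \(K=H\), then \(1-h\) acts as zero. Otherwise, \(K\) is contained in the kernel of \(\chi^{n/p}\) for some~\(p\). Then \(\chi^{n/p}\) is a unitary function on \(H/K\), which trivialises the line bundle associated to this character. So \(1-\chi^{n/p}\) acts as zero. Thus the generators of~\(\Vis^H\) satisfy condition~(3) in Lemma~\ref{lem:telescope}. Then so do all visible objects. This proves that the condition is necessary.

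Conversely, let the obstruction classes vanish. By Lemma~\ref{lem:visible}.(1), it suffices to prove that \(A\) is visible in~\(\KKcat^H\) for each cyclic subgroup~\(H\). We use induction on the order~\(n\) of~\(H\). The case \(n=1\) is trivial. By Lemma~\ref{lem:telescope} and the octahedral axiom, it suffices to show that each factor in~\eqref{eq:s}, acting on~\(A\), has a visible cone.

Let \(K\) be the kernel of \(\chi^{n/p}\). Equivariant Bott periodicity identifies the cone of \(1-\chi^{n/p}\), up to suspension, with \(\Cont(S)\otimes A\), where \(S\) is the circle on which \(H\) acts through \(\chi^{n/p}\). This circle is the union of a closed orbit \(H/K\) and an open subset \(H/K\times\R\). And \(\Cont(H/K)\otimes A\cong\Ind_K^H\Res_H^KA\) is visible by the induction assumption. So the cone of \(1-\chi^{n/p}\) is visible.

For the factor \(1-h\), we embed \(H\) into~\(\T\) by~\(\chi\). The category~\(\KKcat^\Z\) is generated by the objects \(\Cont_0(\Z,B)\) with the translation action (see \cite[Section~2.1]{Meyer:Obstruction}). By Baaj--Skandalis duality~\cite{Baaj-Skandalis}, \(\KKcat^\T\) is generated by trivial actions. Hence \(\Res_\T^H\Ind_H^\T A\) is visible. This is the mapping torus of \(\alpha_h^{-1}\) with the pointwise action of~\(H\). Up to suspension, it is the cone of \(1-h^{-1}=-h^{-1}(1-h)\). So the cone of \(1-h\) is visible.
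\end{proof}

\begin{corollary}
\label{cor:bootstrap}
Let \(G\) be a finite group. A separable \(G\)-\(\Cst\)-algebra~\(A\) belongs to~\(\Boot^G\) if and only if, for each cyclic subgroup \(H\subseteq G\), the crossed product \(A\rtimes H\) belongs to the bootstrap class and \(o_H(\Res_G^HA)=0\).
\end{corollary}

\begin{proof}
The conditions define a localising subcategory that contains the generators of~\(\Boot^G\). So they are necessary. Conversely, assume them. There is an exact triangle \(A'\to A\to A''\to\Sigma A'\) with \(A'\) in~\(\Boot^G\) and \(\K_*(A''\rtimes H)=0\) for all cyclic~\(H\) (see \cite[Section~3]{Meyer:Homology_II}). The algebras \(A''\rtimes H\) belong to the bootstrap class, so they are KK-contractible. And \(A''\) is visible by Theorem~\ref{the:obstruction}. Lemma~\ref{lem:visible}.(2) gives \(\KK^G_0(A'',A'')=0\). So \(A\cong A'\).
\end{proof}

\section{Comparison with crossed products by subgroups}
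\label{sec:comparison}

The functor \(A\mapsto A\rtimes\Gamma\) in Theorem~\ref{the:groups} is faithful. Now we show that the crossed products by subgroups of~\(G\) may fail even to detect whether an object is zero. We begin with finite cyclic groups, where we use the bimodule in Proposition~\ref{pro:bimodule} to evaluate the obstruction class.

\begin{theorem}
\label{the:nonvanishing}
Let \(H\) be a non-trivial finite cyclic group and let \(N\into\Gamma\prto\hat H\) be a Rips extension. Equip \(A\defeq\Cst_\red(\Gamma)\) with the dual action \(\alpha_k(u_t)\defeq q(t)(k)\,u_t\) for \(k\in H\). Then \(o_H(A)\neq0\). The object \(A[s_H^{-1}]\) is invisible and non-zero in~\(\KKcat^H\), and it is represented by an exact \(\Cst\)-algebra.
\end{theorem}

\begin{proof}
Let \(A'\) be \(\Cst_\red(\Gamma)\) with the action \(k\mapsto\alpha_k^{-1}\). Let \((\Hilb,U,\Theta)\) be as in Proposition~\ref{pro:bimodule}. Each factor of~\(\Gamma^2\) permutes the summands~\(\Hilb_x\) freely. So it acts by a multiple of the regular representation, and \(U\) defines a representation of the maximal tensor product \(A\otimes A'\). This is covariant if \(k\in H\) acts on~\(\Hilb_x\) by the scalar \(q(x)(k)\). Thus \(\Theta\) defines a class in \(\KK^H_0(A\otimes A',\C)\). It induces a \(\Z[\hat H]\)-linear map
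\[
c\colon M\defeq\K_0^H(A\otimes A')\to\K_0^H(\C)=\Z[\hat H].
\]
We make~\(M\) a \(\Lambda_H\)-module through the action of~\(\Lambda_H\) on~\(A\).

The group~\(\Gamma\) has property~(T) because \(N\) has finite index. The image of its Kazhdan projection under \(t\mapsto u_t\otimes u_t\) is an \(H\)-invariant projection \(e\in A\otimes A'\). For \(k\in H\), the projection \((\alpha_k\otimes\id)(e)\) acts on~\(\Hilb\) with range
\[
\{\xi\in\Hilb:q(t)(k)\,U_{(t,t)}\xi=\xi\text{ for all }t\in\Gamma\}.
\]
This is the subspace of~\(\Hilb^N\) on which \(\hat H\) acts by the character~\(k^{-1}\). The group~\(H\) acts trivially on it because \(\Hilb^N\subseteq\Hilb_1\). By Proposition~\ref{pro:bimodule}.(3), the index of~\(\Theta^N\) is the trivial representation of~\(\hat H\). Hence
\[
c([e])=1,\qquad c(k\cdot[e])=0\quad\text{for }k\neq1.
\]
So the \(\Lambda_H\)-linear map
\[
M\to\Lambda_H,\qquad y\mapsto\sum_{k\in H}c(k^{-1}y)\,k,
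\]
sends \([e]\) to~\(1\). The element~\(s_H\) is not nilpotent because it becomes a non-zero complex number when we substitute \(\exp(2\pi\mathrm i/n)\) for both \(h\) and~\(\chi\). Thus no power of~\(s_H\) annihilates~\([e]\). The functor \(\K^H_*(-\otimes A')\) is homological and commutes with direct sums. So
\[
\K^H_0\bigl(A[s_H^{-1}]\otimes A'\bigr)\cong M[s_H^{-1}]\neq0.
\]
Therefore, \(A[s_H^{-1}]\) is non-zero, and \(o_H(A)\neq0\) by Lemma~\ref{lem:telescope}. Since \(s_H\) acts invertibly on \(A[s_H^{-1}]\), there are no non-zero arrows to it from visible objects, by Theorem~\ref{the:obstruction} and Lemma~\ref{lem:telescope}. So it is invisible by Lemma~\ref{lem:visible}.

Finally, \(A\) is exact by~\ref{en:H2}. The element~\(s_H\) is an integer combination of classes of equivariant \(^*\)-homomorphisms \(A\to A\otimes\Comp(\ell^2H)\). So the endomorphism of \(\bigoplus_{\mathbb N}A\) whose cone is \(A[s_H^{-1}]\) is represented by a \(^*\)-homomorphism after suspending and stabilising. Its mapping cone is a subalgebra of an exact \(\Cst\)-algebra.
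\end{proof}

\begin{theorem}
\label{the:dichotomy}
Let \(G\) be a countable group with torsion or a disconnected compact Lie group. Then there is a separable, exact \(G\)-\(\Cst\)-algebra that is invisible and non-zero in~\(\KKcat^G\).

If \(G\) is a torsion-free countable group with the Haagerup property or a connected compact Lie group, then all invisible objects of~\(\KKcat^G\) are zero.
\end{theorem}

\begin{proof}
Let \(G\) be countable and let \(H\subseteq G\) be a non-trivial finite cyclic subgroup. Let \(B\) be the invisible \(H\)-\(\Cst\)-algebra in Theorem~\ref{the:nonvanishing}. Then \(\Ind_H^GB\) is exact. It is non-zero in~\(\KKcat^G\) because its restriction to~\(H\) contains~\(B\) as a direct summand. And it is invisible because \((\Ind_H^GB\otimes E)\rtimes G\) is Morita equivalent to \((B\otimes E)\rtimes H\).

Next let \(G\) be a compact Lie group with identity component~\(G_0\) and \(Q\defeq G/G_0\neq1\). We have just found an exact, invisible, non-zero object~\(B\) of~\(\KKcat^Q\). View it as a \(G\)-\(\Cst\)-algebra. The map \(\KK^Q_0(B,B)\to\KK^G_0(B,B)\) has a left inverse, which averages the operator in a cycle and passes to the \(G_0\)-invariant submodule. So \(B\) is non-zero in~\(\KKcat^G\). Let \(E\) be a Type~I \(G\)-\(\Cst\)-algebra. Then \(E'\defeq(E\otimes\Cont(Q))\rtimes G\) is of Type~I because \(G\) is compact (see~\cite{Takesaki}). Let \(Q\) act on it by right translation. The algebra
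\[
(B\otimes E')\rtimes Q\cong\bigl(B\otimes E\otimes\Cont(Q)\bigr)\rtimes(G\times Q)
\]
is KK-contractible. Taking the crossed product by~\(Q\) first, we see that it is Morita equivalent to \((B\otimes E)\rtimes G\). So \(B\) is invisible for~\(G\).

Now let \(A\) be invisible. If \(G\) is discrete, then \(E=\Cont_0(G)\) gives \(A\cong0\) in~\(\KKcat\). For a torsion-free group with the Haagerup property, this implies \(A\cong0\) in~\(\KKcat^G\) by the Higson--Kasparov Theorem (see \cite{Higson-Kasparov} and \cite[Section~8]{Meyer-Nest:BC}). If \(G\) is a connected compact Lie group with maximal torus~\(T\), then \(E=\Cont(G/T)\) gives \(A\rtimes T\cong0\) in~\(\KKcat\). The previous case for~\(\hat T\) and Baaj--Skandalis duality imply \(A\cong0\) in~\(\KKcat^T\). The Dolbeault operator on \(G/T\) has equivariant index~\(1\). So \(A\) is a retract of \(\Cont(G/T)\otimes A\cong\Ind_T^G\Res_G^TA\cong0\).
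\end{proof}

\begin{corollary}
Let \(G\) be a disconnected compact Lie group, for instance, a non-trivial finite group.
\begin{enumerate}
\item The tensor products of finite-dimensional \(G\)-\(\Cst\)-algebras with trivial actions do not generate~\(\KKcat^G\) as a localising subcategory.
\item There is a \(G\)-\(\Cst\)-algebra that is not \(\KK^G\)-equivalent to one of Type~I, although all its twisted crossed products by closed subgroups belong to the bootstrap class.
\end{enumerate}
\end{corollary}

\begin{proof}
Let \(A\) be invisible and non-zero. Let \(E=\Ind_K^G\mathbb M_n\) for an action of a closed subgroup~\(K\) on a matrix algebra. Then \(E\) has a Poincar\'e dual~\(E^*\) of Type~I, and these algebras~\(E\) generate a localising subcategory that contains all Type~I \(G\)-\(\Cst\)-algebras (see~\cite{DEM}). If \(G\) acts trivially on~\(B\), then
\[
\KK^G_*(E\otimes B,A)\cong\KK_*\bigl(B,(E^*\otimes A)\rtimes G\bigr)=0.
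\]
Since \(\id_A\neq0\), the object~\(A\) is not in the localising subcategory generated by all \(E\otimes B\). This implies both statements.
\end{proof}

The first statement is the failure of the strong Baum--Connes property for the dual of~\(G\) mentioned in the introduction. It concerns the generation of the Kasparov category, and it says nothing against the assembly map on K-theory. The second statement shows that the obstruction classes in Corollary~\ref{cor:bootstrap} cannot be left out.

\begin{remark}
Let \(G\) be finite. By Corollary~\ref{cor:bootstrap}, all separable, nuclear \(G\)-\(\Cst\)-algebras belong to~\(\Boot^G\) if and only if two things hold: all separable, nuclear \(\Cst\)-algebras belong to the bootstrap class, and the classes~\(o_H\) vanish for all nuclear \(G\)-\(\Cst\)-algebras. We do not know whether the second statement is true, nor whether it follows from the first. Theorem~\ref{the:dichotomy} shows that it fails for exact \(\Cst\)-algebras whenever \(G\neq1\).
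\end{remark}

\end{document}
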